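\documentclass[reqno,11pt]{amsart}
\usepackage{geometry,mathtools,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathbb D}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\JJ}{\mathcal J_\Lambda}
\newcommand{\Sac}{\Sigma_{\mathrm{ac}}}
\newcommand{\Hac}{\mathcal H_{\mathrm{ac}}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Stability of the Absolutely Continuous Spectrum of Jacobi Matrices Under Independent Random Perturbations}
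\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the absolutely continuous spectrum of a Jacobi matrix with bounded independent entries, with no assumption on their means or on the regularity of their distributions. If the variances are summable, its essential support is almost surely that of the averaged matrix, and the wave operators exist in mean square and are complete. If they are not summable, there is almost surely no absolutely continuous spectrum. In particular, the random form of the Kiselev--Last--Simon conjecture on square-summable perturbations holds for every bounded background, and square-summability is also necessary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}

Let $J$ be the Jacobi matrix on $\ell^2(\N)$, $\N=\{1,2,\dots\}$, given by
\begin{equation}\label{J}
(Ju)_n=a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1},\qquad a_0=1,\quad u_0=0 .
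\end{equation}
For $\Lambda\ge1$, we write $\JJ$ for the class of such matrices with $\Lambda^{-1}\le a_n\le\Lambda$ and $|b_n|\le\Lambda$. The choice $a_n\equiv1$ gives the Schr\"odinger operator $\Delta+b$. Put $m(z)=\langle\delta_1,(J-z)^{-1}\delta_1\rangle$ and
\[
\Sac(J)=\Big\{E\in\R:\ m(E):=\lim_{\epsilon\downarrow0}m(E+i\epsilon)\text{ exists and lies in }\C_+\Big\}.
\]
This set is an essential support of the absolutely continuous spectrum: the restriction of $J$ to its absolutely continuous subspace $\Hac(J)$ is unitarily equivalent to multiplication by $E$ in $L^2(\Sac(J))$. We write $\doteq$ for equality of sets up to Lebesgue measure zero.

Physically, $\Sac(J)$ consists of the energies at which the medium conducts, and one would like to know how much noise it tolerates. We recall what is known; see \cite{DenK} for a survey.

Trace class perturbations preserve $\Sac$ by the Kato--Rosenblum theorem, while general Hilbert--Schmidt perturbations can remove it by the Weyl--von Neumann theorem \cite{Kato}. Perturbations by potentials behave better. For free and periodic backgrounds, Deift and Killip \cite{DK,Kil} proved that a square-summable potential preserves $\Sac$. Kiselev, Last and Simon \cite{KLS03} conjectured the same for an arbitrary background. Quasi-periodic backgrounds were studied by Damanik, Li, You and Zhou \cite{DLYZ}. For small analytic potentials with Diophantine frequency, they showed that the essential spectrum stays purely absolutely continuous when the perturbation has a finite first moment.

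The exponent $2$ first appeared for random perturbations. If one adds to $\Delta$ a sequence of centered i.i.d.\ variables multiplied by $n^{-\gamma}$, the absolutely continuous spectrum survives exactly when $\gamma>1/2$ \cite{Sim82,DSS,KU,KLS98}. Stability was extended to backgrounds of bounded variation by Kaluzhny and Last \cite{KL}. For general backgrounds, the closest work to ours is that of Breuer and Last \cite{BL}. They proved that an independent centered perturbation preserves the part of $\Sac$ on which the variances, weighted by the fourth power of the norm of the unperturbed transfer matrix, are summable. Hence random Hilbert--Schmidt perturbations preserve the part of $\Sac$ on which all solutions are bounded. The Schr\"odinger conjecture predicted that this is almost all of $\Sac$, but Avila \cite{Av} disproved it. Thus \cite{BL} leaves the random form of the Kiselev--Last--Simon conjecture unsettled for general backgrounds.

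In the opposite direction, absolutely continuous spectrum is known to disappear over an arbitrary background when the noise does not decay \cite{Rem,GK}, or when it has a density and decays slowly enough for the Kunz--Souillard method to apply \cite{Sim82,DG}.

\subsection{Independent Perturbations of Arbitrary Backgrounds}

Let $(a_n(\omega),b_n(\omega))$, $n\ge1$, be independent random pairs such that the corresponding matrix $J_\omega$ always belongs to $\JJ$. The pairs need not be identically distributed, and $a_n$ may depend on $b_n$. Set
\begin{equation}\label{setup}
J_0=\EE J_\omega\in\JJ,\qquad s_n^2=\Var a_n+\Var b_n .
\end{equation}
Thus $J_\omega$ is a centered perturbation of the background $J_0$, which can be any element of $\JJ$. Our results concern first the set $\Sac$ and then the dynamics.

\subsubsection{A Dichotomy for the Spectrum}

Our main result is the following.

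\begin{theorem}\label{main}
Let $J_\omega$, $J_0$ and $s_n$ be as above.
\begin{enumerate}
\item If $\sum_ns_n^2<\infty$, then almost surely $\Sac(J_\omega)\doteq\Sac(J_0)$.
\item If $\sum_ns_n^2=\infty$, then almost surely $J_\omega$ has no absolutely continuous spectrum.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) removes the hypothesis on the transfer matrices in \cite{BL}. It also gives the reverse inclusion, so that noise cannot create absolutely continuous spectrum. In part (2) the distributions may be atomic, and the variances may decay or vanish in any pattern. Pairwise independence is not enough for part (2), as the appendix shows.
\end{remark}

\noindent\textbf{Random Signs.} Taking $b_n=v_n\pm g_n$ gives the following at once.

\begin{corollary}\label{signs}
Let $v,g$ be bounded real sequences and let $\varepsilon_n$ be independent fair signs. If $g\in\ell^2$, then almost surely $\Sac(\Delta+v+\varepsilon g)\doteq\Sac(\Delta+v)$. If $g\notin\ell^2$, then almost surely $\Delta+v+\varepsilon g$ has no absolutely continuous spectrum.
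\end{corollary}

So the conclusion of the Kiselev--Last--Simon conjecture holds for every $v$, every $g\in\ell^2$, and almost every choice of signs. We make no claim about a prescribed choice of signs.

\medskip
\noindent\textbf{General Independent Potentials.} For Schr\"odinger operators the boundedness assumption can be dropped, and the answer takes the form of Kolmogorov's three-series theorem. Write $V_n^\Lambda=V_n\mathbf 1_{\{|V_n|\le\Lambda\}}$.

\begin{corollary}\label{three}
Let $V_n$ be arbitrary independent real random variables. If for some $\Lambda\ge1$
\[
\sum_n\PP(|V_n|>\Lambda)<\infty\quad\text{and}\quad\sum_n\Var V_n^\Lambda<\infty,
\]
then almost surely $\Sac(\Delta+V)\doteq\Sac(\Delta+\EE V^\Lambda)$. If there is no such $\Lambda$, then almost surely $\Delta+V$ has no absolutely continuous spectrum.
\end{corollary}

\noindent\textbf{Absence of Embedded Singular Spectrum.} A density at one site makes the surviving spectrum pure.

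\begin{corollary}\label{pure}
Suppose that $\sum_ns_n^2<\infty$ and that the conditional law of $b_1$ given $a_1$ is absolutely continuous. Then almost surely the restriction of the spectral measure of $J_\omega$ to $\Sac(J_0)$ is absolutely continuous.
\end{corollary}

\begin{remark}
A Jacobi matrix on the whole line is a finite rank perturbation of the direct sum of two half-line matrices. Theorem~\ref{main}, applied to each half, therefore determines its absolutely continuous spectrum, including the multiplicity.
\end{remark}

\subsubsection{Scattering Theory}

Wave operators for slowly decaying perturbations of the free operator were constructed in \cite{CK} for deterministic potentials in $L^p$, $p<2$, and in \cite{Bou,RS} for random potentials in higher dimensions. The next result is a version of the Kato--Rosenblum theorem for random Hilbert--Schmidt perturbations of any background.

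\begin{theorem}\label{wave}
Suppose that $\sum_ns_n^2<\infty$. Then for almost every $\omega$ there are unitary operators $W_\pm(\omega):\Hac(J_0)\to\Hac(J_\omega)$ with $J_\omega W_\pm(\omega)=W_\pm(\omega)J_0$, such that for every $\varphi\in\Hac(J_0)$,
\[
\lim_{t\to\pm\infty}\EE\,\big\|e^{itJ_\omega}e^{-itJ_0}\varphi-W_\pm(\omega)\varphi\big\|^2=0 .
\]
\end{theorem}

\begin{remark}
The limit is taken in mean square. We do not prove almost sure convergence as $t\to\pm\infty$.
\end{remark}

\begin{remark}
We indicate where the difficulties lie and how the proofs relate to earlier work. The plan for Theorem~\ref{main}(1) resembles that of \cite[Corollary~5.1 and Lemma~5.1]{DLYZ}. One first proves an a priori bound on the unperturbed transfer matrices that is valid at all length scales. One then transfers it to the perturbed equation by variation of constants and Gronwall's inequality. In \cite{DLYZ} the bound is linear growth and comes from a KAM scheme, which a general background does not have. Ours is Proposition~\ref{apriori}, a fourth moment bound on large sets of energies, where previously the second moment was used \cite{LS}. Its proof combines Zygmund's argument for conjugate functions with Privalov's cone construction (see \cite{Koo}). It is guided by the principle of \cite{BP,Rem} that an operator looks reflectionless on its absolutely continuous spectrum.

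The martingale form of the Gronwall step follows \cite{KLS98,BL}. Since Proposition~\ref{apriori} holds for every matrix in $\JJ$, we can also apply it to $J_\omega$ and regard $J_0$ as the perturbed operator. This gives the reverse inclusion.

For Theorem~\ref{main}(2) there is no reference solution from which to build Pr\"ufer variables. We measure instead how concentrated the law of the Weyl function is in the hyperbolic plane, in the spirit of Csisz\'ar's work on convolution products on groups \cite{Cs}. For Theorem~\ref{wave}, the obstacle is the triangular cutoff in the Volterra equation, and orthogonality in $\omega$ makes it harmless.
\end{remark}

Section~\ref{sec2} fixes notation and lists the classical results that we use. Section~\ref{sec3} contains the estimates on transfer matrices. The two parts of Theorem~\ref{main} are proved in Sections~\ref{sec4} and~\ref{sec5}, and Theorem~\ref{wave} in Section~\ref{sec6}. Corollaries~\ref{three} and~\ref{pure} are deduced in Section~\ref{sec7}.

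\section{Preliminaries}\label{sec2}

Inner products are linear in the second argument, and $P_k$ is the projection of $\ell^2(\N)$ onto the first $k$ coordinates. Every $J\in\JJ$ has its spectrum, and hence $\Sac(J)$, inside $I=[-3\Lambda,3\Lambda]$. Objects attached to $J_0$ and $J_\omega$ carry the superscripts $0$ and $\omega$.

\subsection{Transfer Matrices and Weyl Solutions}

The following facts are standard \cite{Tes}. A sequence $(u_n)_{n\ge0}$ solves $a_{n-1}u_{n-1}+b_nu_n+a_nu_{n+1}=zu_n$ for all $n\ge1$ if and only if
\[
\begin{pmatrix}u_{n+1}\\a_nu_n\end{pmatrix}=M_n(z)\begin{pmatrix}u_1\\u_0\end{pmatrix},\qquad
M_n=S_n\cdots S_1,\qquad S_n(z)=\frac1{a_n}\begin{pmatrix}z-b_n&-1\\a_n^2&0\end{pmatrix}.
\]
Here $M_0$ is the identity. Note that $S_n$ depends only on the pair $(a_n,b_n)$. Since $\det M_n=1$, we have $\|M_n^{-1}\|=\|M_n\|\ge1$.

For $z\in\C_+$, the \emph{Weyl solution} is $\psi_0=-1$, $\psi_n(z)=\langle\delta_n,(J-z)^{-1}\delta_1\rangle$. Its initial vector is $\Psi(z)=(m(z),-1)^T$. Let $m_n$ be the $m$-function of the matrix with coefficients $(a_{n+k},b_{n+k})_{k\ge1}$, so that $m_0=m$. Then
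\begin{equation}\label{strip}
M_n(z)\Psi(z)=-a_n\psi_n(z)\begin{pmatrix}m_n(z)\\-1\end{pmatrix},\qquad
m_{n-1}(z)=\frac1{b_n-z-a_n^2m_n(z)} .
\end{equation}
In particular, changing finitely many coefficients does not change $\Sac(J)$.

For $E\in\Sac(J)$, the vertical limits $\Psi(E)$ and $\psi_n(E)$ exist, and $\Psi(E),\overline{\Psi(E)}$ form a basis of $\C^2$. We call a Borel set $K\subset\Sac(J)$ \emph{tame} if $m(K)$ lies in a compact subset of $\C_+$. For $E$ in a tame set $K$, every $x\in\C^2$ can be written as
\begin{equation}\label{basis}
x=\alpha\Psi(E)+\beta\overline{\Psi(E)},\qquad|\alpha|+|\beta|\le C_K|x|,
\end{equation}
and therefore
\begin{equation}\label{Mpsi}
\|M_n(E)\|\le C_K'\big(|\psi_n(E)|+|\psi_{n+1}(E)|\big).
\end{equation}

The sequence $\im\psi(E)$ is $\im m(E)$ times the solution with $u_0=0$, $u_1=1$. The absolutely continuous part of the spectral measure is $\pi^{-1}\im m(E)\,dE$. So, by the eigenfunction expansion, the map
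\begin{equation}\label{phi}
h\mapsto\varphi_h=\int_{\Sac(J)}h(E)\big(\psi(E)-\overline{\psi(E)}\big)\,dE
\end{equation}
is unitary from $L^2(\Sac(J),4\pi\im m\,dE)$ onto $\Hac(J)$, and it turns multiplication by $E$ into $J$.

\subsection{Boundary Values and Harmonic Measure}

\begin{theorem}[\cite{Koo,GM}]\label{classical}
The following hold.
\begin{enumerate}
\item An analytic map $\C_+\to\C_+$ has finite nontangential limits almost everywhere. So does a bounded harmonic function on $\C_+$, and it is the Poisson integral of these limits. The Poisson integral of $h\in L^\infty(\R)$ has nontangential limit $h$ almost everywhere.
\item There is an absolute constant $C_0$ such that, if $m(z)=\int(t-z)^{-1}d\mu(t)$ for a probability measure $\mu$, then $|\{E:|m(E)|>R\}|\le C_0/R$ for all $R>0$.
\item {\rm(F. and M. Riesz)} On the boundary of a Jordan domain with rectifiable boundary, harmonic measure and arc length are mutually absolutely continuous.
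\end{enumerate}
\end{theorem}

\subsection{Martingales}

\begin{theorem}[\cite{Nev}]\label{mart}
A nonnegative supermartingale converges almost surely to a finite limit. A martingale with square integrable increments converges almost surely on the event where the conditional variances of its increments are summable.
\end{theorem}

The function $m^\omega(z)$ is continuous in $z$ and in the coefficients, with the product topology. Hence all sets of pairs $(E,\omega)$ below are measurable, and we use Fubini's theorem without further comment.

\section{A Priori Bound and Comparison Estimates}\label{sec3}

\subsection{Variation of Constants}

For $J,\widetilde J\in\JJ$, put $U_n=M_n^{-1}\widetilde M_n$. Then $U_0=\mathbf 1$ and
\begin{equation}\label{voc}
U_n=(\mathbf 1+Y_n)U_{n-1},\qquad Y_n=M_{n-1}^{-1}\big(S_n^{-1}\widetilde S_n-\mathbf 1\big)M_{n-1}.
\end{equation}
We will use this for both orders of the pair $J_0,J_\omega$. The middle factors are then
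\[
X_n=(S_n^0)^{-1}S_n^\omega-\mathbf 1,\qquad X_n'=(S_n^\omega)^{-1}S_n^0-\mathbf 1 .
\]

\begin{lemma}\label{Xn}
There is $C_1=C_1(\Lambda)$ such that for all $E\in I$ and $n\ge1$, the four quantities $\|\EE X_n\|$, $\EE\|X_n\|^2$, $\|\EE X_n'\|$, $\EE\|X_n'\|^2$ are at most $C_1s_n^2$.
\end{lemma}

\begin{proof}
Each of $X_n,X_n'$ is a smooth function of $(a_n,b_n)\in[\Lambda^{-1},\Lambda]\times[-\Lambda,\Lambda]$ that vanishes at $(\EE a_n,\EE b_n)$. Its first and second derivatives are bounded in terms of $\Lambda$. Apply Taylor's formula at that point, and note that the linear term has mean zero.
\end{proof}

\subsection{The Fourth Moment Bound}

The next result is deterministic.

\begin{proposition}\label{apriori}
Let $J\in\JJ$. Up to a set of measure zero, $\Sac(J)$ is a countable union of tame sets $K$ for each of which
\begin{equation}\label{L4}
\sup_{n\ge0}\int_K\|M_n(E)\|^4\,dE<\infty .
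\end{equation}
\end{proposition}

\begin{proof}
Let $\eta=\sin(\pi/16)$. For $\zeta\in\C_+$, the set
\[
G=\big\{E\in\Sac(J):|m(E)-\zeta|\le\eta\,|m(E)-\bar\zeta|\big\}
\]
is tame, and countably many sets of this form cover $\Sac(J)$. We may therefore fix $\zeta$ and work on $G$.

\medskip\noindent\textbf{Step 1: An absorbing boundary condition.}
Let $L=J-\bar\zeta^{-1}P_1$. Since $\im(-\bar\zeta^{-1})<0$, we have $\im\langle u,(L-z)u\rangle\le-\im z\,\|u\|^2$. Hence the functions
\[
F_n(z)=\langle\delta_n,(L-z)^{-1}\delta_n\rangle,\qquad n\ge1,
\]
are analytic on $\C_+$ and satisfy
\begin{equation}\label{Fn}
\im F_n(z)>0,\qquad|F_n(z)|\le1/\im z .
\end{equation}
Let $\chi(z)$ be the solution with $\chi_0=-1$ and $\chi_1=\bar\zeta$. Applying $L-z$ to the sequence $k\mapsto\chi_{\min(k,n)}\psi_{\max(k,n)}$ gives $\delta_n$ times the Wronskian $\chi_0\psi_1-\chi_1\psi_0=\bar\zeta-m$. Thus
\[
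F_n(z)=\frac{\chi_n(z)\psi_n(z)}{\bar\zeta-m(z)} .
\]
For $E\in G$, a comparison of initial values shows that
\[
\chi=\frac{m-\bar\zeta}{m-\bar m}\,\big(\bar\psi+r\psi\big),\qquad r=\frac{\bar\zeta-\bar m}{m-\bar\zeta},\qquad|r|\le\eta .
\]
Consequently,
\[
F_n(E)=i\,\frac{|\psi_n(E)|^2+r(E)\psi_n(E)^2}{2\im m(E)} .
\]
Here $\psi_n(E)\neq0$, because $\psi$ and $\bar\psi$ are linearly independent solutions. It follows that for all $E\in G$ and all $n\ge1$,
\begin{equation}\label{arg}
\big|\arg(-iF_n(E))\big|\le\frac\pi{16},\qquad|F_n(E)|\ge\frac{1-\eta}{2\im m(E)}\,|\psi_n(E)|^2 .
\end{equation}

\medskip\noindent\textbf{Step 2: A domain on which the argument is small.}
Let $h$ be the Poisson integral of the indicator function of $\R\setminus G$. By \eqref{Fn}, the harmonic function $\arg(-iF_n)$ is bounded by $\pi/2$. So \eqref{arg} and Theorem~\ref{classical}(1) give
\begin{equation}\label{argz}
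\big|\arg(-iF_n(z))\big|\le\frac\pi{16}+\frac\pi2\,h(z),\qquad z\in\C_+ .
\end{equation}
The function $h$ has nontangential limit $0$ at almost every point of $G$. Thus almost every $E\in G$ belongs, for some $j\in\N$, to the set $G_j$ of points of $G$ such that $h(x+iy)\le1/8$ whenever $y>0$ and $|x-E|\le y\le2/j$. Cut $G_j$ into pieces of diameter less than $1/j$, and exhaust each piece by compact sets. It suffices to treat one such compact set $K_0$. Put
\[
D=\{x+iy:\dist(x,K_0)<y<1/j\}.
\]
Its boundary consists of a Lipschitz graph over an interval and a horizontal segment. So $D$ is a Jordan domain with rectifiable boundary, and $K_0\subset\partial D$. For $z\in\overline D$ and $0<\epsilon<1/j$ we have $h(z+i\epsilon)\le1/8$. The right side of \eqref{argz} at $z+i\epsilon$ is then at most $\pi/8$, and hence
\begin{equation}\label{sq}
|F_n(z+i\epsilon)|^2\le\sqrt2\,\re\big[(-iF_n(z+i\epsilon))^2\big],\qquad z\in\overline D .
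\end{equation}
The domain $D$ does not depend on $n$.

\medskip\noindent\textbf{Step 3: The mean value property.}
Fix $z_0\in D$ and let $\varpi$ be the harmonic measure of $D$ at $z_0$. The right side of \eqref{sq} is harmonic in a neighborhood of $\overline D$. By \eqref{Fn},
\[
\int_{K_0}|F_n(E+i\epsilon)|^2\,d\varpi(E)\le\sqrt2\,|F_n(z_0+i\epsilon)|^2\le\frac{\sqrt2}{(\im z_0)^2}.
\]
By Theorem~\ref{classical}(3), $d\varpi=k(E)\,dE$ on $K_0$, with $k>0$ almost everywhere. Let $\epsilon\downarrow0$ and use Fatou's lemma and the second bound in \eqref{arg}. We obtain
\[
\sup_n\int_{K_0}|\psi_n(E)|^4k(E)\,dE<\infty .
\]
In view of \eqref{Mpsi}, the sets $K=\{E\in K_0:k(E)\ge1/l\}$, $l\in\N$, satisfy \eqref{L4}. They cover almost all of $K_0$.
\end{proof}

Integrating term by term over each $K$ yields the form in which the bound is used first.

\begin{corollary}\label{series}
If $J\in\JJ$ and $\sum_ns_n^2<\infty$, then $\sum_ns_n^2\|M_{n-1}(E)\|^4<\infty$ for almost every $E\in\Sac(J)$.
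\end{corollary}

\subsection{A Stochastic Gronwall Inequality}

\begin{lemma}\label{gron}
Let $(\cF_n)_{n\ge0}$ be a filtration. For $n\ge1$, let $Y_n$ be a bounded $\cF_n$-measurable $2\times2$ matrix, and let $\tau_n\ge0$ be $\cF_{n-1}$-measurable with
\[
\big\|\EE[Y_n|\cF_{n-1}]\big\|\le\tau_n,\qquad\EE\big[\|Y_n\|^2\big|\cF_{n-1}\big]\le\tau_n .
\]
Put $U_n=(\mathbf 1+Y_n)\cdots(\mathbf 1+Y_1)$.
\begin{enumerate}
\item If the $\tau_k$ are nonrandom, then $\EE|U_nx|^2\le\exp\big(3\sum_{k\le n}\tau_k\big)|x|^2$ for all $x\in\C^2$.
\item The sequence $U_n$ converges almost surely on the event $\{\sum_n\tau_n<\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding the square gives
\[
\EE\big[|U_nx|^2\big|\cF_{n-1}\big]\le(1+3\tau_n)|U_{n-1}x|^2,
\]
which proves (1). It also shows that $|U_nx|^2\prod_{k\le n}(1+3\tau_k)^{-1}$ is a nonnegative supermartingale. By Theorem~\ref{mart}, $B=\sup_n\|U_n\|$ is almost surely finite on $\{\sum\tau_n<\infty\}$. The increment $U_n-U_{n-1}=Y_nU_{n-1}$ has conditional mean of norm at most $B\tau_n$, and its entries have conditional variance at most $B^2\tau_n$. On the event in question, the conditional means are therefore summable, and the remaining martingale converges by Theorem~\ref{mart}.
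\end{proof}

\section{Preservation of Absolutely Continuous Spectrum}\label{sec4}

\subsection{Identification of the Weyl Solution}

Convergence of $U_n$ determines the boundary values of the perturbed $m$-function.

\begin{lemma}\label{ident}
Let $J,\widetilde J\in\JJ$. Suppose that $U_n(E)=M_n(E)^{-1}\widetilde M_n(E)$ converges to $U(E)$ for all $E$ in a measurable set $B\subset\Sac(J)$. Then almost every $E\in B$ lies in $\Sac(\widetilde J)$, and there is $c(E)\neq0$ such that
\begin{equation}\label{c}
U(E)^{-1}\Psi(E)=c(E)\widetilde\Psi(E),\qquad|c(E)|^2\im\widetilde m(E)=\im m(E).
\end{equation}
\end{lemma}

\begin{proof}
The quantity $\im(x_1\bar x_2)$, $x\in\C^2$, is invariant under $\mathrm{SL}(2,\R)$. So for $E\in B$ we can write
\[
U_N^{-1}\Psi=c_N\begin{pmatrix}w_N\\-1\end{pmatrix},\qquad U^{-1}\Psi=c\begin{pmatrix}w\\-1\end{pmatrix},
\]
where $w_N,w\in\C_+$, $w_N\to w$, and $|c|^2\im w=\im m$. We must show that $\widetilde m=w$ almost everywhere on $B$.

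Let $J^{(N)}$ have the coefficients of $\widetilde J$ for $n\le N$ and those of $J$ for $n>N$. Let $m^{(N)}$ be its $m$-function. For $z\in\C_+$, \eqref{strip} shows that $(m^{(N)}(z),-1)^T$ is proportional to $\widetilde M_N(z)^{-1}M_N(z)\Psi(z)=U_N(z)^{-1}\Psi(z)$. Hence $m^{(N)}(E)=w_N(E)$ on $B$.

Since $J^{(N)}\to\widetilde J$ strongly, $m^{(N)}\to\widetilde m$ pointwise on $\C_+$. Put $\kappa(w)=(w-i)/(w+i)$. The functions $\kappa\circ m^{(N)}$ are analytic, bounded by $1$, and converge pointwise to $\kappa\circ\widetilde m$. They are Poisson integrals of their boundary values, and the Poisson kernels span a dense subspace of $L^1(\R)$. So the boundary values converge weak-$*$ in $L^\infty(\R)$. On $B$ they also converge pointwise and boundedly to $\kappa\circ w$. The two limits agree almost everywhere on $B$.
\end{proof}

\subsection{Proof of Theorem \ref{main} (1)}\label{sec42}

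Let $\cF_n$ be generated by the pairs $(a_k,b_k)$, $k\le n$. Then $M^\omega_{n-1}$ is $\cF_{n-1}$-measurable, while $X_n$ and $X_n'$ are independent of $\cF_{n-1}$.

First take $(J,\widetilde J)=(J_0,J_\omega)$ in \eqref{voc}, so that $Y_n=(M^0_{n-1})^{-1}X_nM^0_{n-1}$. By Lemma~\ref{Xn}, for each $E\in I$ the hypotheses of Lemma~\ref{gron} hold with
\begin{equation}\label{tau}
\tau_n(E)=C_1s_n^2\|M_{n-1}^0(E)\|^4 .
\end{equation}
By Corollary~\ref{series}, $\sum_n\tau_n(E)<\infty$ for almost every $E\in\Sac(J_0)$. For each such $E$, $U_n(E)$ converges almost surely. Hence, almost surely, $U_n(E)$ converges for almost every $E\in\Sac(J_0)$. Lemma~\ref{ident} gives $|\Sac(J_0)\setminus\Sac(J_\omega)|=0$.

Now take $(J,\widetilde J)=(J_\omega,J_0)$, so that $Y_n=(M^\omega_{n-1})^{-1}X_n'M^\omega_{n-1}$. The hypotheses of Lemma~\ref{gron} hold with the $\cF_{n-1}$-measurable bound
\[
\tau_n^\omega(E)=C_1s_n^2\|M_{n-1}^\omega(E)\|^4 .
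\]
So for each $E\in I$, the event that $\sum_n\tau_n^\omega(E)<\infty$ while $(M_n^\omega)^{-1}M_n^0$ diverges has probability zero. For almost every $\omega$, the set of $E$ where this happens therefore has measure zero. On the other hand, Corollary~\ref{series} applies to $J_\omega$ for every $\omega$, and gives $\sum_n\tau_n^\omega(E)<\infty$ almost everywhere on $\Sac(J_\omega)$. Thus, almost surely, $(M_n^\omega)^{-1}M_n^0$ converges almost everywhere on $\Sac(J_\omega)$. Lemma~\ref{ident} gives $|\Sac(J_\omega)\setminus\Sac(J_0)|=0$. \qed

\section{Destruction of Absolutely Continuous Spectrum}\label{sec5}

Equip $\C_+$ with the hyperbolic metric $|dz|/\im z$. Its distance function $d$ satisfies
\[
\sinh\frac{d(z,w)}2=\frac{|z-w|}{2\sqrt{\im z\,\im w}} .
\]
In this section, integrals over $\C_+$ and the norm $\|\cdot\|_2$ refer to hyperbolic area. We write $\D(z,r)$ for the open hyperbolic disc, and $A_r$ for its area. For a Borel measure $\nu$ on $\C_+$ of mass at most $1$, put
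\[
f_\nu(z)=\nu(\D(z,1)).
\]
Then $0\le f_\nu\le1$ and $\int f_\nu\le A_1$. Moreover, $f_{g_*\nu}=f_\nu\circ g^{-1}$ for every isometry $g$.

\subsection{Displacement by Affine Maps}

A measure that is partly concentrated in a disc cannot be almost invariant under an affine map.

\begin{lemma}\label{displace}
Given $\kappa\in(0,1)$ and $R>0$, there is $c_1=c_1(\kappa,R,\Lambda)>0$ with the following property. Suppose that $\nu$ has mass at most $1$ and that $\nu(\D(z_*,2))\ge\kappa$ for some $z_*\in\C_+$ with $|z_*|\le R$. Let $a,a'\in[\Lambda^{-1},\Lambda]$ and $b,b'\in[-\Lambda,\Lambda]$, and put $\gamma(z)=(a'^2z+b-b')/a^2$. Then
\[
\|f_\nu\circ\gamma-f_\nu\|_2\ge c_1\big(|a-a'|+|b-b'|\big).
\]
\end{lemma}

\begin{proof}
Write $\gamma(z)=\lambda z+v$ and $\rho=|\lambda-1|+|v|$. Then $\lambda\le\Lambda^4$, the number $\rho$ is bounded in terms of $\Lambda$, and $\rho\ge\Lambda^{-2}(|a-a'|+|b-b'|)$. We may assume that $\rho>0$.

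Let $y=\im z_*$ and $\delta=|\gamma(z_*)-z_*|$. Taking imaginary parts gives $y|\lambda-1|\le\delta$. Hence $y|v|\le y\delta+y|\lambda-1|R\le2R\delta$, and so $y\rho\le(1+2R)\delta$. For $l\ge1$ we have
\[
|\gamma^l(z_*)-z_*|=(1+\lambda+\dots+\lambda^{l-1})\,\delta\ge l\lambda^{(l-1)/2}\delta,\qquad\im\gamma^l(z_*)=\lambda^ly .
\]
Therefore
\[
\sinh\frac{d(z_*,\gamma^l(z_*))}2\ge\frac{l\delta}{2y\sqrt\lambda}\ge\frac{l\rho}{2\Lambda^2(1+2R)} .
\]
So there is a positive integer $k\le C(R,\Lambda)/\rho$ such that $d(z_*,\gamma^l(z_*))\ge6$ for all $l\ge k$.

Let $B=\D(z_*,3)$ and $q=\lceil2/\kappa\rceil$. The discs $\gamma^{jk}(B)$, $1\le j\le q$, are disjoint. On one of them, the integral of $f_\nu$ is at most $A_1/q\le\kappa A_1/2$. On the other hand, $\int_Bf_\nu\ge A_1\nu(\D(z_*,2))\ge\kappa A_1$. For that value of $j$,
\[
\frac{\kappa A_1}2\le\int_B\big(f_\nu-f_\nu\circ\gamma^{jk}\big)\le A_3^{1/2}\,\|f_\nu-f_\nu\circ\gamma^{jk}\|_2\le A_3^{1/2}\,qk\,\|f_\nu-f_\nu\circ\gamma\|_2 .
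\]
The last step uses the triangle inequality and the fact that $\gamma$ preserves area. The bound on $k$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main} (2)}

Assume that $|\Sac(J_\omega)|>0$ with positive probability. We will show that $\sum_ns_n^2<\infty$.

For almost every $E$, all the limits $m_n^\omega(E)$ exist and are finite almost surely. For such $E$, let $\nu_n$ be the law of $m_n^\omega(E)$ restricted to $\C_+$, and put $f_n=f_{\nu_n}$. By \eqref{strip},
\[
m_{n-1}^\omega(E)=g_n\big(m_n^\omega(E)\big),\qquad g_n(z)=\frac1{b_n-E-a_n^2z}.
\]
The map $g_n$ is an isometry of $\C_+$, preserves $\R\cup\{\infty\}$, and is independent of $m_n^\omega(E)$. Hence $f_{n-1}=\EE[f_n\circ g_n^{-1}]$.

The random vector $f_n\circ g_n^{-1}\in L^2$ has constant norm $\|f_n\|_2$. Let $(a_n',b_n')$ be an independent copy of $(a_n,b_n)$, with associated map $g_n'$. Computing the variance of this vector in two ways gives
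\begin{equation}\label{var}
\|f_n\|_2^2-\|f_{n-1}\|_2^2=\tfrac12\,\EE\|f_n\circ\gamma_n-f_n\|_2^2,
\end{equation}
where
\[
\gamma_n(z)=g_n^{-1}(g_n'(z))=\frac{a_n'^2z+b_n-b_n'}{a_n^2}.
\]
In particular, $\|f_n\|_2^2$ is nondecreasing in $n$. It never exceeds $A_1$.

By our assumption, $\nu_0\ne0$ for a set of energies of positive measure. So there are $\kappa\in(0,1)$ and a set $Q\subset I$ with $|Q|>0$ such that $\|f_0\|_2^2>\kappa A_1$ for $E\in Q$. Since $\|f_n\|_2^2\le A_1\sup f_n$, for each $E\in Q$ and each $n$ there is a disc $\D(z_1,1)$ with $\nu_n(\D(z_1,1))>\kappa$.

Next we locate this disc. Put $R=2C_0/(\kappa|Q|)$. Theorem~\ref{classical}(2) gives
\[
\int_Q\PP\big(|m_n^\omega(E)|>R\big)\,dE\le\frac{C_0}R=\frac{\kappa|Q|}2 .
\]
So the set $Q_n=\{E\in Q:\PP(|m_n^\omega(E)|>R)\le\kappa\}$ has measure at least $|Q|/2$. For $E\in Q_n$, the disc $\D(z_1,1)$ must contain a point $z_*$ with $|z_*|\le R$, and then $\nu_n(\D(z_*,2))>\kappa$. By Lemma~\ref{displace} and \eqref{var},
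\[
\|f_n\|_2^2-\|f_{n-1}\|_2^2\ge\tfrac12c_1^2\,\EE\big[|a_n-a_n'|^2+|b_n-b_n'|^2\big]=c_1^2s_n^2,\qquad E\in Q_n .
\]
The left side is nonnegative on all of $Q$. Integrating over $Q$ and summing over $n$, we obtain
\[
\tfrac12|Q|\,c_1^2\sum_ns_n^2\le A_1|Q| .
\]
Thus $\sum_ns_n^2<\infty$. \qed

\section{Wave Operators}\label{sec6}

\subsection{Outgoing and Incoming Waves}

Let $J\in\JJ$, and let $h$ be a function on $\Sac(J)$ with $(1+|m|)h\in L^2$. Define two sequences, coordinate by coordinate, by
\[
\Phi_t^+h=\int e^{-itE}h(E)\psi(E)\,dE,\qquad\Phi_t^-h=\int e^{-itE}h(E)\overline{\psi(E)}\,dE .
\]
By \eqref{phi},
\begin{equation}\label{split}
e^{-itJ}\varphi_h=\Phi_t^+h-\Phi_t^-h .
\end{equation}
The next lemma says that the Weyl solution is outgoing; compare \cite{BRS}. The proof is a form of Kato smoothness.

\begin{lemma}\label{out}
We have $\|\Phi_t^\pm h\|\le\sqrt\pi\,\|(1+|m|)h\|_{L^2}$ for all $t$. Moreover, $\|\Phi_t^-h\|\to0$ as $t\to+\infty$.
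\end{lemma}

\begin{proof}
Let $L=J-iP_1$. For a finitely supported sequence $\xi$, put $k(s)=\langle\xi,e^{-isL}\delta_1\rangle$. Since
\[
\frac d{ds}\|e^{isL^*}\xi\|^2=-2|k(s)|^2,
\]
we have $\int_0^\infty|k|^2\le\|\xi\|^2/2$. For $z\in\C_+$, the identity $(L-z)(J-z)^{-1}\delta_1=(1-im(z))\delta_1$ gives
\[
\frac{\langle\xi,\psi(z)\rangle}{1-im(z)}=\langle\xi,(L-z)^{-1}\delta_1\rangle=i\int_0^\infty e^{isz}k(s)\,ds .
\]
The right side belongs to the Hardy space $H^2$, so the identity persists on the real line in the $L^2$ sense. Put $H(s)=\int e^{-isE}(1-im(E))h(E)\,dE$. Then
\[
\langle\xi,\Phi_t^+h\rangle=i\int_0^\infty k(s)H(t-s)\,ds,\qquad\text{so that}\qquad\|\Phi_t^+h\|^2\le\frac12\int_{-\infty}^t|H|^2 .
\]
Plancherel's theorem gives the bound for $\Phi^+_t$, and we also see that $\Phi_t^+h\to0$ as $t\to-\infty$. Finally, $\Phi_t^-h$ is the complex conjugate of $\Phi_{-t}^+\bar h$.
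\end{proof}

\subsection{Comparison of Outgoing Waves}

Assume from now on that $\sum_ns_n^2<\infty$, and let $U_n=(M_n^0)^{-1}M_n^\omega$. By Section~\ref{sec42} and Lemma~\ref{ident}, the limit $U$ and the function $c=c(E,\omega)$ of \eqref{c} are defined for almost every $(E,\omega)$ with $E\in\Sac(J_0)$.

Call a tame set $K\subset\Sac(J_0)$ \emph{good} if it satisfies \eqref{L4} for $J_0$ and if $\sum_n\tau_n(E)$, defined by \eqref{tau}, is bounded on $K$. By Proposition~\ref{apriori} and Corollary~\ref{series}, countably many good sets cover almost all of $\Sac(J_0)$.

\begin{lemma}\label{compare}
Let $h$ be bounded, measurable, and zero outside a good set $K$. Then almost surely $(1+|m^\omega|)\,ch\in L^2$, and
\[
D(t):=\Phi_t^{+,\omega}(ch)-\Phi_t^{+,0}h
\]
tends to $0$ in $\ell^2(\N)$, in probability, as $t\to+\infty$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $K$, $h$ and $\Lambda$, but not on $t$ or on any index. Put $Y_k'=(M^0_{k-1})^{-1}X_k'M^0_{k-1}$, so that $\mathbf 1+Y_k'=(\mathbf 1+Y_k)^{-1}$ with $Y_k$ as in \eqref{voc} for the pair $(J_0,J_\omega)$. These matrices are independent. For $0\le n<N$, let
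\[
Z_{n,N}=U_nU_N^{-1}=(\mathbf 1+Y_{n+1}')\cdots(\mathbf 1+Y_N'),
\]
and put $Z_{n,N}=\mathbf 1$ for $n\ge N$. Lemma~\ref{Xn} and Lemma~\ref{gron}(1), applied with the indices in reverse order, give
\begin{equation}\label{Z}
\EE|Z_{n,N}(E)\Psi^0(E)|^2\le C,\qquad E\in K .
\end{equation}
As $N\to\infty$, $Z_{n,N}\Psi^0$ converges almost everywhere to $U_nU^{-1}\Psi^0$. By \eqref{Z}, the limit is square integrable with respect to $dE\,d\PP$ on $K$, and the convergence also holds in $L^1$. For $n=0$, the limit is $c\,(m^\omega,-1)^T$, which proves the first claim.

For $x\in L^2(K,\C^2)$, define
\[
(\Gamma_tx)_n=\int_Ke^{-itE}\,(1,0)\,M^0_{n-1}(E)\,x(E)\,dE,\qquad n\ge1 .
\]
Decomposing $x$ as in \eqref{basis} gives $\Gamma_tx=\Phi_t^{+,0}\alpha+\Phi_t^{-,0}\beta$. By Lemma~\ref{out},
\begin{equation}\label{Gamma}
\|\Gamma_tx\|\le C\|x\|_{L^2(K)} .
\end{equation}
By \eqref{c}, we have $c\,\psi_n^\omega=(1,0)M^0_{n-1}U_{n-1}U^{-1}\Psi^0$. So $D_n(t)$ is the limit in $L^1(d\PP)$, as $N\to\infty$, of
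\[
D^N_n(t)=\Big(\Gamma_t\big[h\,(Z_{n-1,N}-\mathbf 1)\Psi^0\big]\Big)_n .
\]
Now $Z_{n-1,N}-\mathbf 1=\sum_{k=n}^NY_k'Z_{k,N}$. Hence, for $l<N$,
\[
(\mathbf 1-P_l)D^N(t)=(\mathbf 1-P_l)\sum_{k=l+1}^N(\xi_k+\theta_k),
\]
where
\[
\xi_k=P_k\Gamma_t\big[h\,(Y_k'-\EE Y_k')Z_{k,N}\Psi^0\big],\qquad\theta_k=P_k\Gamma_t\big[h\,(\EE Y_k')Z_{k,N}\Psi^0\big].
\]

The matrix $Z_{k,N}$ depends only on the pairs with index larger than $k$. Given these pairs, $\xi_k$ has mean zero, while $\xi_{k'}$ is determined for $k'>k$. So the $\xi_k$ are orthogonal in $L^2(d\PP;\ell^2)$, and we may estimate each separately and discard the projection $P_k$. By \eqref{Gamma}, independence, \eqref{Z}, Lemma~\ref{Xn} and \eqref{L4},
\[
\EE\|\xi_k\|^2\le Cs_k^2\int_K\|M^0_{k-1}\|^4\,dE\le Cs_k^2 .
\]
In the same way, since $\|\EE Y_k'\|\le C_1s_k^2\|M^0_{k-1}\|^2$,
\[
\EE\|\theta_k\|^2\le Cs_k^4\int_K\|M^0_{k-1}\|^4\,dE\le Cs_k^4 .
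\]
Put $\epsilon_l=\sum_{k>l}s_k^2$. We use orthogonality for the $\xi_k$ and the triangle inequality for the $\theta_k$. Letting $N\to\infty$, Fatou's lemma then gives
\[
\sup_t\,\EE\|(\mathbf 1-P_l)D(t)\|^2\le C(\epsilon_l+\epsilon_l^2).
\]
For fixed $l$, $P_lD(t)\to0$ almost surely by the Riemann--Lebesgue lemma. Since $\epsilon_l\to0$, the proof is complete.
\end{proof}

\subsection{Proof of Theorem \ref{wave}}

By Theorem~\ref{main}(1), almost surely $\Sac(J_\omega)\doteq\Sac(J_0)$. By \eqref{c}, $|c|^2\im m^\omega=\im m^0$ on this set. In view of \eqref{phi}, the formula
\[
W_+(\omega)\varphi^0_h=\varphi^\omega_{ch}
\]
defines a unitary operator from $\Hac(J_0)$ onto $\Hac(J_\omega)$ that intertwines $J_0$ and $J_\omega$. For $h$ as in Lemma~\ref{compare}, \eqref{split} gives
\[
e^{-itJ_\omega}W_+(\omega)\varphi_h^0-e^{-itJ_0}\varphi_h^0=D(t)-\Phi_t^{-,\omega}(ch)+\Phi_t^{-,0}h .
\]
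By Lemmas~\ref{out} and~\ref{compare}, the right side tends to $0$ in probability as $t\to+\infty$. The left side has norm at most $2\|\varphi_h^0\|$, so it tends to $0$ in mean square. These vectors $\varphi_h^0$ span a dense subspace of $\Hac(J_0)$, and all operators involved are isometric. The limit therefore holds for every $\varphi\in\Hac(J_0)$.

Since $J_0$ and $J_\omega$ are real, the statement for $t\to-\infty$ follows with $W_-(\omega)\varphi=\overline{W_+(\omega)\bar\varphi}$. \qed

\section{Proofs of the Corollaries}\label{sec7}

\subsection{Proof of Corollary \ref{three}}

Suppose first that $\sum_n\PP(|V_n|>\Lambda)=\infty$ for every $\Lambda$. By the second Borel--Cantelli lemma, $V$ is almost surely unbounded. The theorem of Simon and Spencer \cite{SS} states that $\Delta+V$ on $\ell^2(\N)$ has no absolutely continuous spectrum whenever $\limsup_n|V_n|=\infty$. This settles the first case.

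Otherwise, let $\Lambda\ge1$ be any number with $\sum_n\PP(|V_n|>\Lambda)<\infty$. Almost surely, $V$ and $V^\Lambda$ differ at only finitely many sites. So $\Sac(\Delta+V)=\Sac(\Delta+V^\Lambda)$ by \eqref{strip}. Now apply Theorem~\ref{main} to $\Delta+V^\Lambda\in\JJ$. \qed

\subsection{Proof of Corollary \ref{pure}}

Let $\mu_\omega$ be the spectral measure of $J_\omega$ and the cyclic vector $\delta_1$. Its singular part is carried by the set where $\im m^\omega(E+i\epsilon)\to\infty$, and so gives no weight to $\Sac(J_\omega)$. It remains to show that $\mu_\omega(B_\omega)=0$ almost surely, where $B_\omega=\Sac(J_0)\setminus\Sac(J_\omega)$.

By Theorem~\ref{main}(1), $|B_\omega|=0$ almost surely. By \eqref{strip}, $B_\omega$ does not depend on $b_1$. Spectral averaging \cite{SW} states that, with all other coefficients fixed, $\int_\R\mu(B)\,db_1=|B|$ for every Borel set $B$. Hence $\mu_\omega(B_\omega)=0$ for Lebesgue almost every $b_1$. The conditional law of $b_1$ given all other coefficients is absolutely continuous, so this holds almost surely. \qed

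\appendix

\section{Pairwise Independence}

The variances alone do not decide the question if the entries are only pairwise independent. The almost Mathieu operator provides an example.

\begin{proposition}
There is a bounded random potential $V$, with pairwise independent and identically distributed entries of positive variance, such that $\Delta+V$ on $\ell^2(\N)$ has absolutely continuous spectrum with positive probability.
\end{proposition}

\begin{proof}
Fix $0<\lambda<1$, let $(\alpha,\theta)$ be uniformly distributed on $\T^2$, and put $V_n=2\lambda\cos2\pi(\theta+n\alpha)$. For $n\ne k$, the map $(\alpha,\theta)\mapsto(\theta+n\alpha,\theta+k\alpha)$ preserves Haar measure. So $V_n$ and $V_k$ are independent and have the same law, with variance $2\lambda^2$. The operator on the whole line has absolutely continuous spectrum for almost every $(\alpha,\theta)$ \cite{Last}. Hence so does one of its restrictions to $n\ge1$ and $n\le-1$. These two restrictions have the same distribution.
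\end{proof}

\end{document}
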